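\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Regularity threshold for the invariance of Lyapunov exponents]{The regularity threshold for the invariance of Lyapunov exponents under orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how regular an orbit equivalence must be in order to preserve the Lyapunov spectrum up to the mean rate of the time change. For $C^1$ vector fields, a modulus of continuity $\omega$ guarantees this if and only if it is Lipschitz. For $C^\ell$ vector fields with $\ell>1$, it does so if and only if $\limsup_{s\to0}\log\omega(s)/\log s=1$. No hyperbolicity is assumed and fixed points are allowed. For the necessity in the $C^1$ case we show that every minimal linear flow on $\bT^3$ is conjugate, by a volume-preserving homeomorphism with any prescribed non-Lipschitz modulus, to the flow of a divergence-free $C^1$ vector field for which volume is a hyperbolic measure. In particular, Pesin's entropy formula fails for $C^1$ area-preserving diffeomorphisms of $\bT^2$.
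\end{abstract}

\maketitle

\section{Introduction}

A number that is used to certify chaos should not depend on the coordinates in which it is computed. For a flow, a change of coordinates consists of a deformation of the phase space and a change of clock. Entropy reacts only to the clock. Lyapunov exponents are defined through derivatives and may react to both, so one would like to know exactly which deformations they tolerate.

Motivated by relativistic dynamics, Gelfert and Motter~\cite[Theorem~1 and Corollary~1]{GM} proved that under a smooth orbit equivalence every Lyapunov exponent is divided by the mean rate of the time change. Their theorem concerns points that are Lyapunov regular for both flows and at which the exponent of the flow direction is simple. Its version for measures assumes hyperbolicity. For time changes that are smooth only along an invariant foliation, see~\cite{But}.

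Less regular deformations have mostly been studied when time is preserved. Lipschitz conjugacies of linear flows are treated in~\cite{KS}. The result closest to ours is due to Rodriguez Hertz~\cite[Section~3]{RH}. Using Pesin's stable manifolds, he showed that a H\"older conjugacy between $C^{1+\theta}$ diffeomorphisms cannot decrease the number of negative exponents, and he noted bounds on the exponents in terms of the H\"older exponent. That method is not available in class $C^1$. Pugh~\cite{Pu} found a hyperbolic orbit without a stable manifold. Bonatti, Crovisier, and Shinohara~\cite{BCS} found, also on surfaces, hyperbolic measures supported on odometers whose points have trivial stable and unstable sets. These examples leave open whether the exponents themselves survive a H\"older conjugacy, and they do not concern volume.

In this paper we identify all moduli of continuity for which the Gelfert--Motter formula holds. We show that: ($i$) the formula holds for bi-Lipschitz orbit equivalences of $C^1$ flows, at individual points and for measures, with no hyperbolicity and, on closed manifolds, with Lyapunov regularity assumed for only one flow; ($ii$) for $C^{1+\theta}$ vector fields it holds precisely for the moduli that are almost Lipschitz along some sequence of scales; ($iii$) for $C^1$ vector fields it fails for \emph{every} non-Lipschitz modulus, and a linear flow on a torus can even be turned into a flow with non-zero exponents Lebesgue almost everywhere. Theorem~\ref{thm:class} collects these statements into a classification.

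Part ($i$) is elementary, and its case of a pure time change will be familiar to readers who use the linear Poincar\'e flow. The main contribution is ($iii$). It also bears on Pesin's entropy formula for volume-preserving systems~\cite{Pe}. That formula is known for $C^1$-generic systems and under domination~\cite{Ta,ST}, and it was recently proved for Sobolev vector fields with slightly more than one derivative~\cite{BCJ}. We show that it is false for general $C^1$ systems. We are not aware of an earlier counterexample.

Section~\ref{sec:2} fixes the setting. Section~\ref{sec:3} compares the linearizations of two equivalent flows over a finite time. The positive results are derived in Section~\ref{sec:4}, and the construction behind ($iii$) occupies Section~\ref{sec:5}, which can be read independently of Sections~\ref{sec:3} and~\ref{sec:4}. We end with some questions that remain open.

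\section{Orbit equivalences and moduli of continuity}\label{sec:2}

Let $M$ and $M'$ be smooth Riemannian manifolds without boundary, of dimension $d\ge2$, and denote both distances by $\rho$. Let $\Phi=\{\varphi^t\}$ and $\Psi=\{\psi^\tau\}$ be flows on $M$ and $M'$ that are $C^1$ jointly in time and space. Their generating vector fields are $f$ and $g$. We put $\widehat M=\{f\ne0\}$ and $\widehat M'=\{g\neq0\}$.

An \emph{orbit equivalence} is a homeomorphism $h\colon M\to M'$ that maps oriented orbits onto oriented orbits. Thus $h(\widehat M)=\widehat M'$, and there is a unique continuous function $\tau\colon\widehat M\times\bR\to\bR$ with $\tau(x,0)=0$ and
\[
h(\varphi^t(x))=\psi^{\tau(x,t)}(h(x)).
\]
It is an additive cocycle over $\Phi$, and each $\tau(x,\cdot)$ is an increasing homeomorphism of $\bR$. We write
\[
r_+(x)=\lim_{t\to\infty}\frac{\tau(x,t)}{t}
\]
when the limit exists. The setting of~\cite{GM} is $h=\id$ and $\tau(x,t)=\int_0^tr(\varphi^s(x))\,ds$.

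Let $\mu$ be an ergodic $\Phi$-invariant probability measure with $\mu(\widehat M)=1$, and assume that $\bar r=\int\tau(x,1)\,d\mu(x)$ is finite. Then $\bar r>0$, and $r_+=\bar r$ almost everywhere. Define a probability measure $\mu_h$ on $M'$ by
\[
\int\xi\,d\mu_h=\frac1{\bar r}\int\!\!\int_0^{\tau(x,1)}\xi(\psi^s(h(x)))\,ds\,d\mu(x).
\]
By the ergodic theorem, for bounded $\xi$ this is the time average of $\xi$ along the orbit of $h(x)$ for $\mu$-almost every $x$. Hence $\mu_h$ is $\Psi$-invariant. For a $\Psi$-invariant Borel set $A$ we have $\mu_h(A)=\mu(h^{-1}(A))$, so $\mu_h$ is ergodic. In the setting of~\cite{GM} we recover $d\mu_h=r\,d\mu/\bar r$.

A \emph{modulus} is a continuous, concave, non-decreasing function $\omega$ on $[0,\infty)$ that vanishes only at $0$. In particular $\omega(s)/s$ is non-increasing. We call $h$ an \emph{$\omega$-equivalence} on a set $U\subset M$ if, for some constant $C$ and all $x,y\in U$,
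\[
\rho(h(x),h(y))\le C\omega(\rho(x,y)),\qquad \rho(x,y)\le C\omega(\rho(h(x),h(y))).
\]
Two conditions on $\omega$ will appear:
\begin{gather}
\sup_{s>0}\frac{\omega(s)}{s}<\infty,\tag{L}\label{L}\\
\limsup_{s\to0}\frac{\log\omega(s)}{\log s}=1.\tag{AL}\label{AL}
\end{gather}
A modulus that equals $s\log(1/s)$ near $0$ satisfies \eqref{AL} but not \eqref{L}.

\section{The linear Poincar\'e flow}\label{sec:3}

For $x\in\widehat M$ let $\cN_x=f(x)^\perp$. The \emph{linear Poincar\'e flow} $P_x^t\colon\cN_x\to\cN_{\varphi^t(x)}$ is $D_x\varphi^t$ followed by the orthogonal projection. We write $Q_y^\tau$ for the linear Poincar\'e flow of $\Psi$. Singular values $\sigma_1\le\sigma_2\le\cdots$ are listed in increasing order.

For small $a>0$, the map $(v,s)\mapsto\varphi^s(\exp_xv)$, where $v\in\cN_x$, $|v|<a$, and $|s|<a$, is a $C^1$ diffeomorphism onto a neighborhood of $x$. Let $\pi_x$ be the first component of its inverse. Then $D_x\pi_x$ is the orthogonal projection onto $\cN_x$. The number $a$ can be chosen uniformly on compact subsets of $\widehat M$. We use the same notation for $\Psi$.

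Fix $x\in\widehat M$ and $t\ge0$, and put
\[
x'=\varphi^t(x),\quad y=h(x),\quad y'=h(x'),\quad \tau=\tau(x,t),\quad P=P_x^t,\quad Q=Q_y^\tau .
\]
Near the origins of the normal spaces we have the holonomies
\[
\cP=\pi_{x'}\circ\varphi^t\circ\exp_x,\qquad \cQ=\pi_{y'}\circ\psi^\tau\circ\exp_y,
\]
which are $C^1$ with $D_0\cP=P$ and $D_0\cQ=Q$. We also have the continuous maps
\[
u=\pi_y\circ h\circ\exp_x,\qquad u'=\pi_{y'}\circ h\circ\exp_{x'},\qquad \check u=\pi_x\circ h^{-1}\circ\exp_y .
\]
Since $h^{-1}$ maps short orbit arcs to short orbit arcs, $\check u\circ u=\id$ near $0$.

\begin{lemma}\label{lem:conj}
We have $u'\circ\cP=\cQ\circ u$ on every ball about $0\in\cN_x$ on which both sides are defined.
\end{lemma}

\begin{proof}
By construction, the points $\exp_{y'}u'(\cP(v))$ and $\exp_{y'}\cQ(u(v))$ have the form $\psi^{s_i(v)}(h(\exp_xv))$, $i=1,2$, where $s_1$ and $s_2$ are continuous and $s_1(0)=s_2(0)=\tau$. Both points lie on the central section of the flow box at $y'$. Therefore $|s_1(v)-s_2(v)|<a$ implies $s_1(v)=s_2(v)$. As the ball is connected, $s_1=s_2$.
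\end{proof}

The next lemma takes the place of the derivative of $h$.

\begin{lemma}\label{lem:BU}
Let $1\le k\le d-1$, and suppose that $u$ is defined on the sphere $\{|v|=\varepsilon\}$. Then this sphere contains a vector $v$ such that, with $w=u(v)-u(-v)$,
\[
|Pv|\le\sigma_k(P)\,\varepsilon\qquad\text{and}\qquad |Qw|\ge\sigma_k(Q)\,|w|.
\]
\end{lemma}

\begin{proof}
Let $V\subset\cN_x$ be spanned by the first $k$ singular directions of $P$, and let $W\subset\cN_y$ be spanned by the first $k-1$ singular directions of $Q$. Restrict $u$ to the sphere of $V$ and project orthogonally onto $W$. By the Borsuk--Ulam theorem the resulting map takes the same value at some $v$ and $-v$. Then $w\perp W$.
\end{proof}

Let $\Lip(h,x)$ be the limit of the Lipschitz constants of $h$ on balls shrinking to $x$.

\begin{proposition}\label{prop:lip}
If $\Lip(h^{-1},y)$ and $\Lip(h,x')$ are finite, then for every $k$
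\[
\sigma_k(Q)\le\Lip(h^{-1},y)\,\Lip(h,x')\,\sigma_k(P).
\]
\end{proposition}

\begin{proof}
Take $v$ and $w$ from Lemma~\ref{lem:BU} and let $\varepsilon\to0$. From $\check u\circ u=\id$ we get $2\varepsilon\le(\Lip(h^{-1},y)+o(1))|w|$. Since $\cP$ and $\cQ$ are $C^1$, Lemma~\ref{lem:conj} gives
\begin{align*}
(\sigma_k(Q)-o(1))|w|&\le|\cQ(u(v))-\cQ(u(-v))|=|u'(\cP(v))-u'(\cP(-v))|\\
&\le(\Lip(h,x')+o(1))\,2\varepsilon\,\sigma_k(P).
\end{align*}
The two inequalities prove the claim.
\end{proof}

When the derivatives are H\"older continuous, one can work at a single scale that is only exponentially small in $t$.

\begin{proposition}\label{prop:hol}
Let $M$ and $M'$ be closed, and let $f$ and $g$ be of class $C^{1+\theta}$, $0<\theta\le1$. Let $h$ be an $\omega$-equivalence on a neighborhood of a compact set $Z\subset\widehat M$. There is a constant $C_1$ with the following property. If $x,x'\in Z$, $0<s\le e^{-C_1(1+t+\tau)}$, and $K=\omega(s)/s$ satisfies $K\le s^{-1/4}$, then
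\[
\sigma_k(Q)\le C_1K^2\sigma_k(P)\qquad\text{for every }k.
\]
\end{proposition}

\begin{proof}
Constants $C$ below do not depend on $x$, $t$, or $s$. By compactness, $u$, $u'$, and $\check u$ are defined and have modulus $C\omega$ on balls of a fixed radius, and $\check u\circ u=\id$ on such a ball. By concavity and monotonicity,
\begin{equation}\label{eq:conc}
\omega(s')\le K\max\{s',s\}\qquad\text{for all }s'\ge0.
\end{equation}
Put $\Theta=e^{C(1+t+\tau)}$. For $C$ large, Gronwall's inequality shows that $\cP$ is defined on the ball of radius $\Theta^{-1}$, that $\|P^{\pm1}\|\le\Theta$, and that $\|D_v\cP-P\|\le\Theta|v|^\theta$. On the ball of radius $(2\Theta^2)^{-1/\theta}$ we therefore have
\[
\tfrac12|P(v_1-v_2)|\le|\cP(v_1)-\cP(v_2)|\le\tfrac32|P(v_1-v_2)|.
\]
The same statements hold for $\cQ$ and $Q$.

Let $\varepsilon=s^{1/2}$. For $|v|\le\varepsilon$ we have $|u(v)|\le CK\varepsilon\le Cs^{1/4}$ and $|\cP(v)|\le2\Theta s^{1/2}$. So if $C_1$ is large, all the estimates above and Lemma~\ref{lem:conj} apply on this ball. We may also assume $CKs<2\varepsilon$ and $\sigma_k(P)\varepsilon\ge s$.

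Take $v$ and $w$ from Lemma~\ref{lem:BU}. By \eqref{eq:conc} we have $2\varepsilon\le CK\max\{|w|,s\}$, and hence $2\varepsilon\le CK|w|$. On the other hand,
\[
\tfrac12\sigma_k(Q)|w|\le|u'(\cP(v))-u'(\cP(-v))|\le CK\max\{3\sigma_k(P)\varepsilon,s\}=3CK\sigma_k(P)\varepsilon .
\]
Thus $\sigma_k(Q)\le3C^2K^2\sigma_k(P)$.
\end{proof}

\section{Transformation of Lyapunov exponents}\label{sec:4}

\subsection{Individual orbits}

A family $A(t)$, $t\ge0$, of linear isomorphisms from a Euclidean space to Euclidean spaces is \emph{forward regular} if there are a basis $(v_i)$ and real numbers $\lambda_i$ such that
\[
\frac1t\log|A(t)v_i|\to\lambda_i,\qquad\frac1t\log|\det A(t)|\to\sum_i\lambda_i .
\]
We order these \emph{exponents} increasingly. The normalized images of the $v_i$ span a volume $e^{o(t)}$. Consequently $\frac1t\log\sigma_i(A(t))\to\lambda_i$, and any non-zero vector can be made a member of such a basis.

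A point $x$ is forward regular for $\Phi$ if $D_x\varphi^t$ is. We then denote its exponents by $\lambda_i^\Phi(x)$. Every Lyapunov regular point is forward regular~\cite{BP}. If $x\in\widehat M$ is forward regular, choose a basis as above that contains $f(x)$, and project its other members to $\cN_x$. Projection does not increase norms, and $|\det P_x^t|=|\det D_x\varphi^t|\,|f(x)|/|f(\varphi^t(x))|$. Hadamard's inequality then shows that $P_x^t$ is forward regular. Thus the spectrum at $x$ consists of the exponents of $P_x^t$ together with the \emph{flow exponent} $\lim_{t\to\infty}\frac1t\log|f(\varphi^t(x))|$.

We put $\cL(x)=\max\{\Lip(h,x),\Lip(h^{-1},h(x))\}$.

\begin{theorem}\label{thm:point}
Let $x\in\widehat M$ satisfy $0<r_+(x)<\infty$. Assume that $\cL$ is finite along the forward orbit of $x$ and that $\log\cL(\varphi^t(x))=o(t)$.
\begin{enumerate}
\item[(a)] For $k=1,\dots,d-1$,
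\[
r_+(x)\limsup_{\tau\to\infty}\frac1\tau\log\sigma_k(Q^\tau_{h(x)})=\limsup_{t\to\infty}\frac1t\log\sigma_k(P_x^t),
\]
and the same holds for the lower limits.
\item[(b)] If $x$ is forward regular for $\Phi$ and $h(x)$ is forward regular for $\Psi$, then
\[
\lambda_i^\Psi(h(x))\,r_+(x)=\lambda_i^\Phi(x),\qquad i=1,\dots,d.
\]
\item[(c)] If $x$ is forward regular for $\Phi$, and $g$ is $C^1$ with bounded covariant derivative, then $h(x)$ is forward regular for $\Psi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:lip}, applied to $h$ and to $h^{-1}$, gives
\[
\big|\log\sigma_k(Q_{h(x)}^{\tau(x,t)})-\log\sigma_k(P_x^t)\big|\le\log\cL(x)+\log\cL(\varphi^t(x)).
\]
This proves (a).

Now let $x$ be forward regular with flow exponent $\chi$, and assume the hypothesis of (b) or of (c). Fix $\eta\in(0,1)$ and consider the orbit arc of $x$ between the times $t$ and $(1+\eta)t$. The logarithm of its length is $(\chi+O(\eta)+o(1))t$. The same is true for its image under $h$, by the assumption on $\cL$. The image is a $\Psi$-orbit arc of duration $(\eta r_+(x)+o(1))t$. Under either hypothesis, $\log|g|$ varies along it by at most $(O(\eta)+o(1))t$. Letting $t\to\infty$ and then $\eta\to0$, we obtain
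\[
\frac1t\log|g(h(\varphi^t(x)))|\to\chi .
\]
So the flow exponent at $h(x)$ exists and equals $\chi/r_+(x)$. Together with (a), this proves (b).

For (c) we use two classical facts about linear differential equations with bounded coefficients. First, such an equation is forward regular if all singular values of its fundamental matrix have exact exponential rates~\cite[Proposition~1.3]{Ru}. Second, by Lyapunov's criterion and Perron's triangularization, it is forward regular if for some basis of solutions and every $i$ the volume spanned by the first $i$ solutions has an exact exponential rate~\cite[Section~1.3]{BP}. By (a) and the first fact, $Q^\tau_{h(x)}$ is forward regular. Let $v_2,\dots,v_d$ be a basis as in the definition. The volume spanned by the images of $g(h(x)),v_2,\dots,v_i$ under $D\psi^\tau$ is $|g(\psi^\tau(h(x)))|$ times the volume spanned by $Q^\tau_{h(x)} v_2,\dots,Q^\tau_{h(x)} v_i$. Both factors have exact rates, so the second fact applies.
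\end{proof}

\begin{remark}
For $h=\id$ we have $\cL=1$. At non-fixed points, part (b) is then Theorem~1 of~\cite{GM} without the assumption that the exponent of the flow direction is simple. Part (c) removes the regularity assumption on the second flow, and part (a) needs none at all.
\end{remark}

\subsection{Invariant measures}

On a closed manifold, almost every point of an ergodic measure $\mu$ is forward regular with the same exponents $\lambda_i^\Phi(\mu)$. Regularity of $h$ near a single point turns out to be enough.

\begin{theorem}\label{thm:meas}
Let $M$ and $M'$ be closed. Let $\mu$ be ergodic with $\mu(\widehat M)=1$ and $\bar r<\infty$, and let $h$ be an $\omega$-equivalence on a neighborhood of some point of $\widehat M\cap\operatorname{supp}\mu$. Assume either that
\begin{enumerate}
\item[(a)] $\omega$ satisfies \eqref{L}, or that
\item[(b)] $\omega$ satisfies \eqref{AL} and $f$, $g$ are $C^{1+\theta}$ for some $\theta>0$.
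\end{enumerate}
Then
\begin{equation}\label{eq:main}
\lambda_i^\Psi(\mu_h)\,\bar r=\lambda_i^\Phi(\mu),\qquad i=1,\dots,d.
\end{equation}
\end{theorem}

\begin{proof}
Choose a compact set $Z\subset\widehat M$ with $\mu(Z)>0$ such that $h$ is an $\omega$-equivalence on a neighborhood of $Z$. Almost every $x\in Z$ has the following properties: $x$ and $h(x)$ are forward regular with the exponents of $\mu$ and $\mu_h$, we have $r_+(x)=\bar r$, and the orbit of $x$ visits $Z$ with frequency $\mu(Z)$. Fix such a point. Because of the returns to $Z$, both flow exponents vanish. Moreover, every sequence of times tending to infinity is asymptotic to a sequence of return times to $Z$.

It remains to find return times $t_n\to\infty$ such that
\begin{equation}\label{eq:ret}
\log\sigma_k(Q_{h(x)}^{\tau(x,t_n)})-\log\sigma_k(P_x^{t_n})=o(t_n)\qquad\text{for every }k.
\end{equation}
In case (a), any return times will do, by Proposition~\ref{prop:lip} for $h$ and $h^{-1}$. In case (b), choose $s_n\to0$ such that $K_n=\omega(s_n)/s_n$ satisfies $\log K_n=o(\log(1/s_n))$. Let $C_1$ be a constant that serves in Proposition~\ref{prop:hol} for both $h$ and $h^{-1}$, and take return times
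\[
t_n\sim\frac{\log(1/s_n)}{2C_1(1+\bar r)} .
\]
The proposition applies for large $n$ and gives \eqref{eq:ret}.
\end{proof}

\begin{example}[Necessity of \eqref{AL}]\label{ex:AL}
If \eqref{AL} fails, there is $\gamma\in(0,1)$ with $\omega(s)\ge s^\gamma$ for all small $s$. On $\bT^3=\bR^3/\bZ^3$ consider
\[
f=(-\sin2\pi x_1,-\sin2\pi x_2,1),\qquad g=(-\gamma\sin2\pi x_1,-\sin2\pi x_2,1).
\]
The function $\tan\pi x_1$ decays like $e^{-2\pi t}$ along $\Phi$ and like $e^{-2\pi\gamma t}$ along $\Psi$. Define a circle homeomorphism $h_0$ by $\tan\pi h_0(x_1)=\operatorname{sgn}(\tan\pi x_1)|\tan\pi x_1|^\gamma$. It is $\gamma$-H\"older with Lipschitz inverse, so $h=h_0\times\id$ is an $\omega$-equivalence, and it preserves time. On the periodic orbit $x_1=x_2=0$, the spectrum $(-2\pi,-2\pi,0)$ becomes $(-2\pi,-2\pi\gamma,0)$.
\end{example}

\section{Creation of non-zero exponents}\label{sec:5}

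In this section $\omega$ is a modulus that violates \eqref{L}, so that $\omega(s)/s\to\infty$ as $s\to0$. We write points of $\bT^3$ as $p=(x,z)$ with $x\in\bT^2$, call the vectors of $\bR^2=\bR^2\times\{0\}$ \emph{horizontal}, and denote Lebesgue measure by $m$. Fix $\alpha=(\alpha',1)\in\bR^2\times\bR$ with rationally independent entries. Up to a constant rescaling of time, $p\mapsto p+t\alpha$ is the general minimal linear flow on $\bT^3$.

For $\bZ^3$-periodic maps $u\colon\bR^3\to\bR^3$ we use the complete norms
\[
\|u\|_{C^1}=\sup|u|+\sup\|Du\|,\qquad \|u\|_\omega=\sup|u|+\sup_{p\ne p'}\frac{|u(p)-u(p')|}{\omega(|p-p'|)} .
\]
The assumption on $\omega$ enters only through the following observation:
\begin{equation}\label{eq:interp}
\text{if }\sup_n\Lip(u_n)<\infty\text{ and }\sup|u_n|\to0,\text{ then }\|u_n\|_\omega\to0.
\end{equation}
Indeed, for any $s>0$ the quotient in the norm is at most $\Lip(u_n)s/\omega(s)$ when $|p-p'|\le s$, and at most $2\sup|u_n|/\omega(s)$ otherwise.

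\subsection{Smooth symmetric conjugates of the linear flow}

We use approximation by conjugation in the manner of Anosov and Katok~\cite{AK}. As in~\cite{BCS}, the limit will have a positive exponent because finite-time growth passes to $C^1$ limits. The perturbations are small rotations in tiny discs placed along a tower, as in Bochi's proof of the Ma\~n\'e--Bochi theorem~\cite{Bo}. Here they serve to prevent cancellations instead of producing them.

The difficulty is that the perturbed flow must remain conjugate to the linear one. Each rotation must therefore be undone exactly, in reverse order, and without slowing down the growth. We achieve this by keeping all conjugacies odd. An orbit that passes near the origin then meets, after the passage, almost the same distortions as it met before, in reverse order.

Let $\cH$ be the group of $C^\infty$ diffeomorphisms $H$ of $\bR^3$ such that $H-\id$ is $\bZ^3$-periodic and
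\[
H(x,z)=(H_z(x),z),\qquad \det DH_z=1,\qquad H(-p)=-H(p).
\]
We also regard them as diffeomorphisms of $\bT^3$. For $H\in\cH$ put $B_H(p)=D_xH_z\in\SL(2,\bR)$ and $f_H=H_*\alpha$. Note that
\begin{equation}\label{eq:even}
B_H(-p)=B_H(p).
\end{equation}
The vector field $f_H$ is divergence free and has third component $1$.

For any $C^1$ vector field $f$ with these two properties, let $A^t_f(q)\in\SL(2,\bR)$ be the restriction of $D_q\varphi^t$ to horizontal vectors, and put
\[
\Lambda_t(f)=\frac1t\int\log\|A_f^t\|\,dm .
\]
This depends continuously on $f$ in the $C^1$ topology. We have $1\le\|A^t_f\|\le e^{|t|\sup\|Df\|}$ and
\[
A^t_{f_H}(H(p))=B_H(p+t\alpha)B_H(p)^{-1}.
\]
We shall often use that a matrix in $\SL(2,\bR)$ has the same norm as its inverse.

Let $L\ge S>0$. Cutting $[0,L]$ at the points $s+jS$ and averaging over $s\in[0,S)$ gives
\begin{equation}\label{eq:sub}
\log\|A_f^L(q)\|\le\frac1S\int_0^L\log\|A^S_f(\varphi^t(q))\|\,dt+2S\sup\|Df\|.
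\end{equation}

Call $T\ge1$ \emph{admissible} if the translation by $T\alpha$ is minimal on $\bT^3$, and hence uniquely ergodic. All but countably many $T\ge1$ are admissible. The first lemma starts the induction.

\begin{lemma}\label{lem:start}
For all $c,\eta>0$ there are $H\in\cH$ and an admissible $T$ such that
\[
\|f_H-\alpha\|_{C^1}\le\eta,\qquad\|H^{\pm1}-\id\|_\omega\le\eta,\qquad T\Lambda_T(f_H)\ge c.
\]
\end{lemma}

\begin{proof}
Choose $\xi\in\bZ^2$ and $n\in\bZ$ such that $\beta=\xi\cdot\alpha'+n$ is positive and small. As $\beta\to0$ we have $|\xi|\to\infty$, and $|n|/|\xi|$ stays bounded. Let $e_1=\xi/|\xi|$ and let $e_2$ be a horizontal unit vector orthogonal to it. Put $\gamma(p)=2\pi(\xi\cdot x+nz)$, fix $\sigma$ with $\log\sigma=c+1$, and define
\[
H(p)=p+\frac{\sigma}{2\pi|\xi|}\sin\gamma(p)\,e_2 .
\]
Since $\gamma\circ H=\gamma$, the inverse is obtained by changing the sign of $\sigma$, and $H\in\cH$. Moreover,
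\[
f_H=\alpha+\frac{\sigma\beta}{|\xi|}\cos\gamma\;e_2,\qquad B_H=I+\sigma\cos\gamma\;e_2e_1^{\top}.
\]
As $\beta\to0$, we get $\|f_H-\alpha\|_{C^1}\to0$, and $\|H^{\pm1}-\id\|_\omega\to0$ by \eqref{eq:interp}. In time $T=1/(2\beta)$ the phase $\gamma$ advances by $\pi$, so $\|A^T_{f_H}\|\ge2\sigma|\cos\gamma|$. The mean of $\log|2\cos\gamma|$ is zero, and therefore $T\Lambda_T(f_H)\ge c+1$. Finally, move $T$ slightly to make it admissible.
\end{proof}

Next we need a Rokhlin tower that is symmetric and whose middle floor is close to the origin. We write $|Y|$ for area.

\begin{lemma}\label{lem:tower}
Let $a,\kappa\in(0,1/2)$ and $T\ge1$. There are arbitrarily large integers $J$ for which, with $L=JT$, some finite union $Y$ of disjoint closed squares in $\{y\in\bR^2\colon|y|<a\}$ has the following properties: $Y\cap(-Y)=\emptyset$, the map $(y,t)\mapsto y+t\alpha$ from $(Y\cup-Y)\times[-L,L]$ to $\bT^3$ is injective, and
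\[
1-\kappa\le4L|Y|\le1.
\]
\end{lemma}

\begin{proof}
Let $R$ be the translation of $\bT^2$ by $\alpha'$. By minimality and compactness there is $n_0$ such that every sufficiently small square is mapped into the disc $\{|y|<a\}$ by some $R^j$ with $0\le j\le n_0$. Take $\xi$ and a small $\beta>0$ as in the previous proof, and put
\[
\Sigma=\{x\in\bT^2\colon\xi\cdot x\in(0,\beta/2)\bmod1\}.
\]
This set has area $\beta/2$ and is disjoint from $-\Sigma$. The set $\Sigma\cup-\Sigma$ is disjoint from its image under $R^k$ whenever $0<|k|\le1/\beta-1$.

Fill a proportion at least $1-\kappa/2$ of $\Sigma$ with finitely many small disjoint closed squares. Move each of them into the disc by some $R^j$ with $0\le j\le n_0$, and let $Y$ be the union of the images. Then $-Y$ consists of the images of the opposite squares under the maps $R^{-j}$. Let $J$ be the largest integer with $2JT+2n_0\le1/\beta-1$.

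Suppose that $R^kR^jx=R^{j'}x'$ for points $x,x'$ of the original squares or their opposites, where $j,j'$ are the corresponding shifts and $|k|\le2L$. Then $|k+j-j'|\le1/\beta-1$, so $x=x'$. Hence $j=j'$ and $k=0$. This proves the disjointness and the injectivity. The map $(y,t)\mapsto y+t\alpha$ has Jacobian $1$, so its image has volume $4L|Y|\le1$. Finally, $4L|Y|\ge2L\beta(1-\kappa/2)$, and $2L\beta\to1$ as $\beta\to0$.
\end{proof}

Let $R_\vartheta$ denote the rotation of $\bR^2$ by the angle $\vartheta$.

\begin{lemma}\label{lem:rot}
For $A,W\in\SL(2,\bR)$ and $0<\vartheta_0\le1$ there is $\vartheta\in\{0,\vartheta_0\}$ with $\|AR_\vartheta W\|\ge\frac14\vartheta_0\|A\|\|W\|$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the oriented angle from the direction most expanded by $A$ to the image of the direction most expanded by $W$. Then $\|AR_\vartheta W\|\ge\|A\|\|W\||\cos(\gamma+\vartheta)|$. It remains to note that $|\cos\gamma|+|\cos(\gamma+\vartheta_0)|\ge\sin\vartheta_0\ge\vartheta_0/2$.
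\end{proof}

\subsection{Extension of finite-time growth}

The following proposition propagates growth from a time $T$ to any other time $S$. It is essential that the constant $c(\delta)$ does not depend on $H$, $T$, or $S$.

\begin{proposition}\label{prop:key}
For every $\delta\in(0,1)$ there is $c(\delta)>0$ with the following property. Let $H\in\cH$ satisfy $\|f_H-\alpha\|_{C^1}\le1$, let $T$ be admissible, and let $S>0$. Then there is $H'\in\cH$ such that
\begin{gather}
\|f_{H'}-f_H\|_{C^1}\le\delta,\qquad\|(H')^{\pm1}-H^{\pm1}\|_\omega\le\delta,\label{eq:close}\\
\Lambda_S(f_{H'})\ge(1-\delta)\Lambda_T(f_H)-\frac{c(\delta)}T.\label{eq:grow}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: constants and the tower.}
Put $\kappa=\delta/5$. Let $\mathbb D\subset\bR^2$ be the closed unit disc. Take a smooth radial function $\chi\colon\bR^2\to[0,1]$ that is supported in the interior of $\mathbb D$ and equals $1$ on the concentric disc of area $(1-\kappa)|\mathbb D|$. The vector field $w(\zeta)=\chi(\zeta)R_{\pi/2}\zeta$ is divergence free, and its time-$\vartheta$ map equals $R_\vartheta$ on the smaller disc. Set
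\[
c_0=\sup\|Dw\|\ge1,\qquad\vartheta_0=\frac{\delta}{120(2+|\alpha|)c_0},\qquad c(\delta)=2+\log\frac{16}{\vartheta_0}.
\]
In particular $e^{c_0\vartheta_0}\le2$.

Write $B=B_H$, $B_t=B(t\alpha)$, and $\Lambda=\Lambda_T(f_H)$. By \eqref{eq:even} and the bound on $Df_H$,
\begin{equation}\label{eq:Bt}
B_{-t}=B_t,\qquad\|B_tB_s^{-1}\|\le e^{|t-s|}.
\end{equation}
By uniform continuity there is $a\in(0,1/2)$ such that
\begin{equation}\label{eq:a}
\|B(y+t\alpha)B_t^{-1}\|\le2\qquad\text{for all }|y|\le a\text{ and all }t\in\bR.
\end{equation}
Take $J$, $L$, and $Y$ from Lemma~\ref{lem:tower}. Put $t_j=-L+jT$ and $A_j=B_{t_{j+1}}B_{t_j}^{-1}$. The numbers $\log\|A_j\|$ are the values of a continuous function with mean $T\Lambda$ along an orbit of the translation by $T\alpha$. By unique ergodicity we can take $J$ so large that
\begin{equation}\label{eq:J}
\frac1J\sum_{j=0}^{J-1}\log\|A_j\|\ge T\Lambda-1\qquad\text{and}\qquad J\ge4S+2.
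\end{equation}
All these objects are now fixed. The rest of the construction depends on a small parameter $\varepsilon\in(0,1)$, and the constants in $O(\cdot)$ will not depend on it.

\smallskip
\emph{Step 2: the rotations.}
We construct smooth area-preserving diffeomorphisms $K_0=\id,K_1,\dots,K_J$ of $Y$, equal to the identity near $\partial Y$. We keep track of
\[
W_j(y)=B_{t_j}\,DK_j(y)\,B_{t_0}^{-1}.
\]
Suppose that $K_j$ is given. By Vitali's theorem, a proportion at least $1-\kappa$ of $Y$ can be filled with finitely many disjoint ellipses
\[
E=y_E+\rho_EB_{t_j}^{-1}\mathbb D\subset\operatorname{int}Y
\]
of diameter at most $\varepsilon$. We take them so small that $W_E=W_j(K_j^{-1}(y_E))$ satisfies $\|W_E^{-1}W_j(y)\|\le2$ whenever $K_j(y)\in E$. Let $\vartheta_E$ be the angle given by Lemma~\ref{lem:rot} for $A_j$ and $W_E$.

Let $v_j$ be the vector field that vanishes outside the ellipses and equals, on $E$, the image of $\vartheta_Ew$ under the map $\zeta\mapsto y_E+\rho_EB_{t_j}^{-1}\zeta$. It is smooth and divergence free, and
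\begin{equation}\label{eq:vj}
|v_j|\le\varepsilon,\qquad\|B_{t_j}\,Dv_j\,B_{t_j}^{-1}\|\le c_0\vartheta_0 .
\end{equation}
Let $\Gamma_j^s$ be its flow, and put $K_{j+1}=\Gamma_j^1\circ K_j$. Then
\[
W_{j+1}(y)=A_j\,C_j(y)\,W_j(y),\qquad\text{where }C_j(y)=B_{t_j}\,D\Gamma^1_j(K_j(y))\,B_{t_j}^{-1}.
\]
We have $\|C_j\|\le2$ everywhere, and hence $\|W_{j+1}\|\ge\|W_j\|/(2\|A_j\|)$. Since $K_j$ preserves area, on a proportion at least $1-2\kappa$ of $Y$ the point $K_j(y)$ lies in the inner part of some ellipse $E$. There $C_j(y)=R_{\vartheta_E}$, so that
\[
\|W_{j+1}(y)\|\ge\frac12\|A_jR_{\vartheta_E}W_E\|\ge\frac{\vartheta_0}{8}\|A_j\|\|W_E\|\ge\frac{\vartheta_0}{16}\|A_j\|\|W_j(y)\|.
\]
Thus the mean of $\log\|W_j\|$ over $Y$ increases by at least $(1-4\kappa)\log\|A_j\|-\log(16/\vartheta_0)$ at step $j$. Since $W_0=I$, we obtain from \eqref{eq:J}
\begin{equation}\label{eq:WJ}
\frac1{|Y|}\int_Y\log\|W_J\|\,dy\ge J\big((1-4\kappa)T\Lambda-c(\delta)+1\big).
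\end{equation}

\smallskip
\emph{Step 3: undoing the rotations.}
Fix a smooth function $b\colon\bR\to[0,1]$ with $|b'|\le2$ that equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. On $Y$ define
\[
k_t=\Gamma_j^{\,b(t-t_j)}\circ K_j\quad\text{for }t\in[t_j,t_{j+1}],\qquad k_t=k_{-t}\quad\text{for }t\in[0,L].
\]
Extend $k_t$ to $-Y$ by $k_t(-y)=-k_t(y)$. This family is smooth in $(y,t)$. It is the identity for $t$ near $\pm L$ and for $y$ near the boundary of $Y\cup-Y$. Hence
\[
G(y+t\alpha)=k_t(y)+t\alpha
\]
defines a diffeomorphism of the tower, which we extend by the identity. The two symmetries of $k_t$ show that $G$ is odd, so $G\in\cH$. We set $H'=H\circ G$.

\smallskip
\emph{Step 4: proof of \eqref{eq:close}.}
The matrix $Dk_t$ is a product of at most $J$ factors of norm at most $2\sup\|B\|^2$. Also $|\partial_tk_t|\le2\varepsilon$ and $|k_t-\id|\le J\varepsilon$. Thus $G$ and $G^{-1}$ have Lipschitz constants bounded independently of $\varepsilon$, and they converge uniformly to the identity as $\varepsilon\to0$. By \eqref{eq:interp}, the second inequality in \eqref{eq:close} holds for small $\varepsilon$.

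We have $G_*\alpha=\alpha+v$, where $v$ is horizontal and supported in the tower. At a point $p=\pm y\pm t\alpha$, with $y\in Y$, $t\in[t_j,t_{j+1}]$, and independent signs, we have $v(p)=\pm b'(t-t_j)v_j(y)$. Hence $v$ and $\partial_\alpha v$ are $O(\varepsilon)$. The difference $u=f_{H'}-f_H$ is given by
\[
u(H(p))=B(p)v(p).
\]
Therefore $u=O(\varepsilon)$, and its derivative in the direction of $f_H$, namely $\partial_\alpha(Bv)$, is $O(\varepsilon)$. Its derivative in the horizontal directions at $H(p)$ is
\[
B(p)\,D_yv(p)\,B(p)^{-1}+O(\varepsilon).
\]
Where $b'(t-t_j)\ne0$ we have $t\in[t_j,t_j+1]$. Then \eqref{eq:Bt} and \eqref{eq:a} give $\|B(p)B_{t_j}^{-1}\|\le2e$ for all four choices of signs. This is where the symmetry is used. By \eqref{eq:vj}, the main term above has norm at most $2(2e)^2c_0\vartheta_0\le60c_0\vartheta_0$.

Every unit vector is the sum of a horizontal vector of length at most $2+|\alpha|$ and a multiple of $f_H$ with coefficient in $[-1,1]$. So $\|u\|_{C^1}\le\delta/2+O(\varepsilon)$, which is at most $\delta$ for small $\varepsilon$. In particular $\sup\|Df_{H'}\|\le2$.

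\smallskip
\emph{Step 5: proof of \eqref{eq:grow}.}
Write $A^t=A^t_{f_{H'}}$. In the tower we have $B_{H'}(y+t\alpha)=B(k_t(y)+t\alpha)\,Dk_t(y)$, and therefore
\begin{align*}
A^L(H'(y-L\alpha))&=B(k_0(y))\,Dk_0(y)\,B(y-L\alpha)^{-1},\\
A^L(H'(y))^{-1}&=B(k_0(y))\,Dk_0(y)\,B(y+L\alpha)^{-1}.
\end{align*}
On $Y$ we have $k_0=K_J$. By \eqref{eq:a} and $B_L=B_{-L}$, for $y\in Y$ both matrices have norm at least $\|W_J(y)\|/4$. The same bound holds for the two matrices at $-y$.

Now apply \eqref{eq:sub} to the two halves of each orbit segment of the tower. Since $H'$ preserves $m$ and $\log\|A^S\|\ge0$, we get
\begin{align*}
\Lambda_S(f_{H'})&\ge\frac1S\int_{Y\cup-Y}\int_{-L}^L\log\|A^S(H'(y+t\alpha))\|\,dt\,dy\\
&\ge4\int_Y\big(\log\|W_J\|-\log4-4S\big)\,dy\\
&\ge4L|Y|\Big((1-4\kappa)\Lambda-\frac{c(\delta)}T\Big).
\end{align*}
The last line uses \eqref{eq:WJ} and $J\ge4S+2$. Since $1-\kappa\le4L|Y|\le1$ and $5\kappa=\delta$, this gives \eqref{eq:grow}.
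\end{proof}

\subsection{The limit flow}

\begin{theorem}\label{thm:ex}
Let $\alpha=(\alpha',1)$ have rationally independent entries, let $\omega$ be a modulus that violates \eqref{L}, and let $\varepsilon>0$. There are a divergence-free $C^1$ vector field $f$ on $\bT^3$ and a volume-preserving homeomorphism $h$ of $\bT^3$ such that
\begin{enumerate}
\item[(a)] $\|f-\alpha\|_{C^1}\le\varepsilon$ and $\|h^{\pm1}-\id\|_\omega\le\varepsilon$;
\item[(b)] the flow of $f$ satisfies $\varphi^t(h(p))=h(p+t\alpha)$ for all $p$ and $t$;
\item[(c)] for some $\lambda>0$, its Lyapunov exponents are $-\lambda$, $0$, $\lambda$ at Lebesgue almost every point.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\varepsilon<1/2$. Put $\delta_n=2^{-n-2}\varepsilon$ for $n\ge0$. Let $H_0$ and $T_0$ be given by Lemma~\ref{lem:start} with $\eta=\varepsilon/2$ and $c=8c(\delta_0)$, and put $a_0=\Lambda_{T_0}(f_{H_0})>0$. Choose admissible times $T_n\to\infty$ such that
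\[
c(\delta_n)/T_n\le2^{-n-3}a_0\qquad\text{for all }n\ge0.
\]
For $n=0$ this holds by the choice of $c$.

Define $H_{n+1}$ by applying Proposition~\ref{prop:key} to $H_n$ with $\delta=\delta_n$, $T=T_n$, and $S=T_{n+1}$. This is legitimate because $\sum_n\delta_n=\varepsilon/2$, so that the fields $f_n=f_{H_n}$ stay within $\varepsilon$ of $\alpha$ in the $C^1$ norm. By \eqref{eq:close}, the fields $f_n$ converge in $C^1$ to a field $f$, and the maps $H_n^{\pm1}$ converge in the norm $\|\cdot\|_\omega$ to mutually inverse maps $h^{\pm1}$. Preservation of volume, (a), and (b) pass to the limit. The third component of $f$ is $1$.

By \eqref{eq:grow} and induction,
\[
\Lambda_{T_n}(f_n)\ge a_0\Big(1-\sum_{j<n}(\delta_j+2^{-j-3})\Big)\ge\frac{a_0}2 .
\]
Fix $S>0$. Integrating \eqref{eq:sub} with $L=T_n\ge S$ gives $\Lambda_S(f_n)\ge a_0/2-2S/T_n$. Letting $n\to\infty$, we conclude that $\Lambda_S(f)\ge a_0/2$ for every $S$.

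By (b), the measure $m$ is ergodic for the flow of $f$. By the subadditive ergodic theorem, the larger exponent of $A_f^t$ is $\lambda=\lim_{S\to\infty}\Lambda_S(f)\ge a_0/2$ almost everywhere. The smaller one is $-\lambda$, since $\det A_f^t=1$. The flow direction contributes the exponent $0$.
\end{proof}

Restricting $\varphi^1$ and $h$ to the torus $\{z=0\}$ gives the following.

\begin{corollary}\label{cor:pesin}
Every minimal translation of $\bT^2$ is a $C^1$ limit of area-preserving $C^1$ diffeomorphisms that are topologically conjugate to it and have non-zero Lyapunov exponents Lebesgue almost everywhere. These diffeomorphisms have zero topological entropy, so they violate Pesin's entropy formula. They have no periodic points, and the stable and unstable sets of every point are trivial.
\end{corollary}

We can now state the classification. Let $1\le\ell\le\infty$, where non-integer values refer to H\"older classes. Say that $\omega$ \emph{preserves exponents in class $C^\ell$} if \eqref{eq:main} holds for all $C^\ell$ vector fields $f$, $g$ on closed manifolds, all $\omega$-equivalences $h$ between their flows, and all ergodic $\mu$ with $\mu(\widehat M)=1$ and $\bar r<\infty$.

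\begin{theorem}\label{thm:class}
Let $\omega$ be any modulus.
\begin{enumerate}
\item[(a)] It preserves exponents in class $C^1$ if and only if it satisfies \eqref{L}. If it does not, then even the numbers of positive, zero, and negative exponents of volume can change under an $\omega$-equivalence that preserves both time and volume.
\item[(b)] For $\ell>1$, it preserves exponents in class $C^\ell$ if and only if it satisfies \eqref{AL}.
\end{enumerate}
\end{theorem}

\begin{proof}
Sufficiency is Theorem~\ref{thm:meas}. Necessity in (b) is Example~\ref{ex:AL}. Necessity in (a) is Theorem~\ref{thm:ex}, since all exponents of a linear flow vanish.
\end{proof}

\section{Concluding remarks}

Whether Lyapunov exponents give a coordinate-independent test for chaos depends on the smoothness of the system as well as on that of the coordinates. Changes of clock with a finite positive mean rate, combined with bi-Lipschitz changes of space, only rescale the spectrum. For $C^1$ systems nothing weaker is safe. A change of coordinates that misses being Lipschitz by an arbitrarily slowly growing factor can make quasi-periodic motion non-uniformly hyperbolic. In particular, the H\"older hypothesis on the derivatives in the result of Rodriguez Hertz~\cite{RH} cannot be dropped.

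Two questions are not answered here. The first concerns the signs of the exponents of smooth systems. For $C^{1+\theta}$ diffeomorphisms they are preserved by bi-H\"older conjugacies~\cite{RH}, and we have not determined whether a weaker modulus would suffice. The second concerns the classes between $C^1$ and $C^{1+\theta}$. By Pesin's formula, the derivative of the vector field in Theorem~\ref{thm:ex} is not H\"older continuous, but our construction gives no explicit modulus for it. It would be interesting to know how close to H\"older it can be, and how this depends on $\omega$.

\begin{thebibliography}{99}

\bibitem{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{BP} L.~Barreira and Ya.~Pesin, \emph{Lyapunov Exponents and Smooth Ergodic Theory}, University Lecture Series 23, Amer. Math. Soc., 2002.

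\bibitem{Bo} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem{BCS} C.~Bonatti, S.~Crovisier, and K.~Shinohara, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory revisited}, J. Mod. Dyn. \textbf{7} (2013), 605--618.

\bibitem{BCJ} E.~Bru\'e, M.~Colombo, and C.~J.~P. Johansson, \emph{Pesin's entropy formula for non-smooth maps and flows}, arXiv:2612.11268.

\bibitem{But} C.~Butler, \emph{Characterizing symmetric spaces by their Lyapunov spectra}, arXiv:1709.08066.

\bibitem{GM} K.~Gelfert and A.~E. Motter, \emph{(Non)Invariance of dynamical quantities for orbit equivalent flows}, Comm. Math. Phys. \textbf{300} (2010), 411--433; arXiv:1010.1791.

\bibitem{KS} C.~Kawan and T.~Stender, \emph{Lipschitz conjugacy of linear flows}, J. London Math. Soc. \textbf{80} (2009), 699--715.

\bibitem{Pe} Ya.~Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys \textbf{32} (1977), no.~4, 55--114.

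\bibitem{Pu} C.~Pugh, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory}, Publ. Math. IH\'ES \textbf{59} (1984), 143--161.

\bibitem{RH} F.~Rodriguez Hertz, \emph{Global rigidity of certain abelian actions by toral automorphisms}, J. Mod. Dyn. \textbf{1} (2007), 425--442; arXiv:math/0609651.

\bibitem{Ru} D.~Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES \textbf{50} (1979), 27--58.

\bibitem{ST} W.~Sun and X.~Tian, \emph{Dominated splitting and Pesin's entropy formula}, Discrete Contin. Dyn. Syst. \textbf{32} (2012), 1421--1434.

\bibitem{Ta} A.~Tahzibi, \emph{$C^1$-generic Pesin's entropy formula}, C. R. Acad. Sci. Paris, Ser.~I \textbf{335} (2002), 1057--1062.

\end{thebibliography}

\end{document}
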